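\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[a4paper,left=3cm,right=3cm,top=2.54cm,bottom=2.54cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{conj}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}
\title[Soliton resolution for mass-critical inhomogeneous NLS]{Soliton resolution for mass-critical inhomogeneous NLS with porous coefficients when $d\ge5$}
\author{Claude}
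\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the mass-critical inhomogeneous nonlinear Schr\"odinger equation $i\partial_tu+\Delta u+|x|^{-b}k(x/|x|)|u|^{\frac{4-2b}{d}}u=0$ with $d\ge5$, $0<b<2$ and $k$ bounded. Suppose that the support of $k$ is a totally disconnected subset of an open hemisphere; it may fill the hemisphere up to an arbitrarily small measure. We prove that every $L^2$ solution, of any size and without symmetry, global or not, decomposes into a free wave and finitely many decoupled solitons. The remainder tends to zero in $L^2$ on dyadic annuli, uniformly, and it tends to zero in $L^2(\R^d)$ outside a set of times of density zero. In particular, the mass concentrated by a finite time blowup is a sum of soliton masses.

The proof has two parts. For every bounded $k$, including $k\equiv1$, we reduce the resolution to a Liouville theorem for solutions that emit no radiation. We then prove this Liouville theorem, at arbitrary mass, for the coefficients above. It rests on a Rellich theorem for sources supported in a cone and on a nondegeneracy argument from the obstacle problem.
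\end{abstract}
\maketitle

\section{Introduction}\label{S:1}
This paper concerns the equation
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u+K(x)|u|^{p}u=0,\qquad (t,x)\in\R\times\R^d,\\
u|_{t=0}=u_0\in L^2(\R^d),
\end{cases}
\end{equation}
where, throughout,
\[
d\ge5,\qquad 0<b<2,\qquad p=\frac{4-2b}{d},\qquad K(x)=|x|^{-b}k\Big(\frac{x}{|x|}\Big),\qquad k\in L^\infty(\Sp^{d-1};\R).
\]
The choices $k\equiv1$ and $k\equiv-1$ give the usual focusing and defocusing mass-critical inhomogeneous NLS. For every $k$, the equation conserves the mass $M(u)=\|u(t)\|_{L^2}^2$. It is invariant under the scaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ and under the pseudo-conformal transformation
\begin{equation}\label{pc}
u(t,x)=(T-t)^{-\frac d2}e^{-\frac{i|x|^2}{4(T-t)}}\,\widetilde u\Big(\frac1{T-t},\frac x{T-t}\Big).
\end{equation}
Our aim is to describe solutions of arbitrary mass. We write $F(u)=K|u|^pu$.

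\begin{defn}[Solutions]
A \emph{weak solution} on an interval $I$ is a bounded, weakly continuous map $u:I\to L^2$ which solves the equation in the sense of distributions. It is a \emph{strong solution} if also $u\in C(I;L^2)\cap L^\gamma_{\rm loc}(I;L^{\rho,2})$, where $\gamma=2(p+1)$ and $\frac2\gamma+\frac d\rho=\frac d2$. A strong solution on $[0,\infty)$ \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$.
\end{defn}

\begin{defn}[Solitons]
Let $\mathcal Q$ be the set of nonzero complex-valued $H^1$ solutions of $\Delta Q+F(Q)=Q$, and put $Q_{[\lambda]}=\lambda^{-d/2}Q(\cdot/\lambda)$. A \emph{standing wave} is a solution $e^{it/\lambda^2}Q_{[\lambda]}$ with $Q\in\mathcal Q$ and $\lambda>0$.
\end{defn}

We first recall the situation for the classical focusing equation ($b=0$, $k\equiv1$). Dodson proved scattering below the mass of the ground state \cite{Dodson1}, and classified the nonscattering solutions with exactly this mass in dimensions up to $15$ (see \cite{Dodson2}). Slightly above it, Merle and Rapha\"el \cite{MR} showed that log-log blowup solutions split into a concentrating ground state and a remainder which converges in $L^2$. For weak sequential convergence to the ground state in this range of masses, see \cite{Dodson3}. For $H^1$ blowup solutions of arbitrary mass, Zhang \cite{Zhang} recently proved the mass decomposition conjectured in \cite{MR}: $|u(t)|^2dx$ converges to an integrable density plus finitely many Dirac masses, each at least as large as the mass of the ground state.

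For $b>0$, Liu, Miao and Zheng \cite{LMZ} proved scattering for all $L^2$ data when $k\equiv-1$, and below the mass of the ground state when $k\equiv1$. At this mass, Combet and Genoud \cite{CG} classified the $H^1$ solutions that blow up, and Liu \cite{Liu} classified the global $H^1$ solutions when $b>\frac12$. These are the first cases of the following conjecture.

\begin{conj}[Soliton resolution]\label{CJ}
Near the end of its lifespan, every strong solution of \eqref{nls} is the sum of a free wave, finitely many rescaled solitons, and a vanishing remainder.
\end{conj}

The central difficulty at large mass is to show that a solution which does not radiate is a standing wave. For $H^1$-bounded solutions of related equations, Tao \cite{Tao1,Tao2} constructed a compact attractor and reduced the conjecture to such a Liouville theorem. See also Liu and Soffer \cite{LS} for decompositions into a free wave and a weakly localized part. Resolution theorems are known for the energy-critical wave equation, for example for all times in the radial three-dimensional case \cite{DKM} and along a sequence of times without symmetry \cite{DJKM}. Among mass-critical Schr\"odinger models, they are known for the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO} and for the Calogero--Moser derivative NLS \cite{KK,TZ}. Those proofs use self-duality or integrability.

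We prove the Liouville theorem, and deduce the resolution, for the following coefficients. Supports are always essential supports.

\begin{defn}[Porous coefficient]
The function $k$ is \emph{porous} if $\supp k$ is totally disconnected and contained in an open hemisphere.
\end{defn}

For example, let $C\subset\R$ be a Cantor set of positive measure, and let $E$ be the radial projection of $\{1\}\times C^{d-1}$ to the sphere. Then $k_0\mathbf 1_E$ is porous for every bounded $k_0$, and $E$ can be chosen to fill the hemisphere $\{x_1>0\}$ up to an arbitrarily small measure. Thus any homogeneous nonlinear medium in a half-space becomes porous when a small set of rays is removed. If $k\ge0$ is not zero, then constrained minimization gives $\mathcal Q\ne\emptyset$, and \eqref{pc} gives solutions that blow up in finite time.

For a solution with maximal forward lifespan $[0,T_+)$, we put
\[
I(t)=\begin{cases}[0,t]&\text{if }T_+=\infty,\\ [t,T_+)&\text{if }T_+<\infty,\end{cases}
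\qquad \ell(t)=|I(t)|^{1/2}.
\]
So $\ell(t)$ is the self-similar scale.

\begin{thm}[Soliton resolution]\label{T:1}
Let $d\ge5$, $0<b<2$, and let $k$ be porous. Let $u_0\in L^2(\R^d)$, and let $u$ be the strong solution of \eqref{nls} on $[0,T_+)$. There exist $u_+\in L^2$, an integer $J\ge0$, scales $\lambda_j(t)>0$, and solitons $Q_j(t)$ in a fixed $H^1$-compact subset of $\mathcal Q$, such that
\begin{equation}\label{dec}
u(t)=e^{it\Delta}u_++\sum_{j=1}^JQ_j(t)_{[\lambda_j(t)]}+r(t),
\end{equation}
and the following hold as $t\to T_+$.
\begin{enumerate}
\item[(i)] $\lambda_j(t)/\lambda_{j+1}(t)\to0$ for $1\le j\le J$, where $\lambda_{J+1}=\ell$.
\item[(ii)] $\sup_{R>0}\|r(t)\|_{L^2(R\le|x|<2R)}\to0$.
\item[(iii)] $|I(t)|^{-1}\int_{I(t)}\|r(s)\|_{L^2(\R^d)}^2\,ds\to0$. Hence $r(t)\to0$ in $L^2(\R^d)$ outside a set of times of density zero at $T_+$.
\item[(iv)] $M(u)=M(u_+)+\sum_{j=1}^JM(Q_j^*)$ for some $Q_1^*,\dots,Q_J^*\in\mathcal Q$.
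\end{enumerate}
We have $J=0$ if and only if $T_+=\infty$ and $u$ scatters. If the set $\{M(Q):Q\in\mathcal Q\}$ has empty interior, then $r(t)\to0$ in $L^2(\R^d)$ with no exceptional times.
\end{thm}

\begin{cor}[The concentrated mass]\label{C:1}
If $T_+<\infty$ in Theorem \ref{T:1}, and $u^*=e^{iT_+\Delta}u_+$, then
\[
|u(t)|^2dx\rightharpoonup|u^*|^2dx+\Big(\sum_{j=1}^JM(Q_j^*)\Big)\delta_0\qquad\text{as }t\to T_+ .
\]
\end{cor}

To explain the proof we need one more definition.

\begin{defn}[Non-radiative solution]
A weak solution $U$ on $\R$ is \emph{non-radiative} if $e^{-it\Delta}U(t)\rightharpoonup0$ in $L^2$ as $t\to+\infty$ and as $t\to-\infty$. We say that $k$ has the \emph{Liouville property} if every nonzero non-radiative solution is a standing wave.
\end{defn}

Extended by zero, the almost periodic solutions considered in \cite{LMZ} are non-radiative. A priori, a non-radiative solution may also have several scales, or blow up and reappear. Theorem \ref{T:1} and Corollary \ref{C:1} follow from the next two results.

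\begin{thm}[Reduction]\label{T:red}
Let $k$ be any bounded real function, and let $u$ be a strong solution with maximal forward lifespan $[0,T_+)$.
\begin{enumerate}
\item[(a)] There is $u_+\in L^2$ such that $\|u(t)-e^{it\Delta}u_+\|_{L^2}^2\to m:=M(u)-M(u_+)$ as $t\to T_+$, and
\[
\lim_{L\to\infty}\limsup_{t\to T_+}\|u(t)-e^{it\Delta}u_+\|_{L^2(|x|\ge L\ell(t))}=0.
\]
In particular, if $T_+<\infty$, then $|u(t)|^2dx\rightharpoonup|e^{iT_+\Delta}u_+|^2dx+m\delta_0$.
\item[(b)] If $k$ has the Liouville property, all the conclusions of Theorem \ref{T:1} hold with this $u_+$.
\end{enumerate}
\end{thm}

\begin{thm}[Liouville theorem]\label{T:L}
Every porous $k$ has the Liouville property.
\end{thm}

\begin{rem}
Theorem \ref{T:red} covers $k\equiv1$, but we do not prove the Liouville property in that case. Nor do we know whether the set of soliton masses always has empty interior. The condition $d\ge5$ makes $F(u)$ locally integrable for every $u\in L^2$, so that a concentrating soliton leaves no point source in a weak limit.
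\end{rem}

Theorem \ref{T:red} is based on the double Duhamel argument of \cite{CKSTT}, which Tao \cite{Tao1} used to construct his attractor. At the mass-critical exponent the double integral just fails to converge absolutely. We recover a power gain by integrating the inner source in time before pairing it with the outer one.

For Theorem \ref{T:L} we study the time spectrum of $U$, as Komech and Komech \cite{Komech} did for a nonlinearity concentrated at a point. There are three steps.
\begin{enumerate}
\item The part of $U$ with radiating time frequencies vanishes in a half-space free of the nonlinearity. This is a time-dependent relative of the Rellich theorem in conical domains \cite{BFHT}. By porosity, this part then vanishes everywhere, so $U(\cdot,x)$ extends holomorphically to the upper half-plane.
\item On $\supp K$, the same is true of $U^2|U|^{np}$ for every integer $n\ge0$. The induction on $n$ uses the nondegeneracy argument for the obstacle problem \cite{Caffarelli}. The idea that irregular media must radiate, and its link with free boundaries, come from linear scattering theory \cite{BPS,CV,SS}.
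\item It follows that $|U|$ is independent of time on $\supp K$. The equation becomes linear with a static potential, and spectral theory finishes the proof.
\end{enumerate}

Section \ref{S:2} collects notation and basic estimates. Section \ref{S:3} proves Theorem \ref{T:red}. Section \ref{S:4} contains the Rellich theorem, and Section \ref{S:5} completes the proof of Theorem \ref{T:L}.

\section{Preliminaries}\label{S:2}
\subsection{Some notations}
Implicit constants may depend on $d$, $b$, $k$ and on the $L^\infty_tL^2_x$ norm of the solution under study. We write $\la f,g\ra=\int f\bar g\,dx$, $\|f\|_s=\|f\|_{L^s(\R^d)}$, and
\[
A_R=\{R\le|x|<2R\},\qquad \mu_R(f)=\|f\|_{L^2(A_R)},\qquad \|f\|_B=\sup_{R>0}\mu_R(f).
\]
Sums over $R$ and $N$ are dyadic. The Littlewood--Paley multipliers $P_N$, $P_{\le N}$, $P_{>N}$ are the usual ones, and $P_1$ has a real symbol $\psi$ supported in $\frac12\le|\xi|\le2$.

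For functions of time, $\hat\eta(\tau)=\int e^{-i\tau t}\eta(t)\,dt$, and $\eta*U$ is convolution in time. Let
\[
\mathcal T=\{\eta\in\mathcal S(\R):\hat\eta\in C_c^\infty(-\infty,0)\}.
\]
A bounded function $h$ of time, scalar or vector-valued, is \emph{one-sided} if $\eta*h=0$ for all $\eta\in\mathcal T$. The scalar one-sided functions form the Hardy space $H^\infty_+$ of the upper half-plane. This is a closed subalgebra of $L^\infty(\R)$, and a nonzero element cannot vanish on an interval.

\subsection{Nonlinear estimates and local theory}
Note that $0<p<1$. Put $q=\frac2{1+p}$, so that $d(\frac1q-\frac12)=2-b$. H\"older's inequality gives
\begin{equation}\label{Fq}
\|F(f)\|_{L^q(A_R)}\lesssim R^{-b}\mu_R(f)^{1+p},\qquad
\|F(f)\|_{L^1(A_R)}\lesssim R^{\frac d2-2}\mu_R(f)^{1+p}.
\end{equation}
Using the first bound for $R>1/N$, the second for $R\le1/N$, and Bernstein's inequality, we get
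\begin{equation}\label{Flow}
\|P_{\le N}F(f)\|_2\lesssim N^2\|f\|_2^{1+p}.
\end{equation}
Let $w_t(x)=\la t\ra^{-d/2}\big\la x/\la t\ra\big\ra^{-d}$. By stationary phase and \eqref{Fq},
\begin{equation}\label{tail}
|e^{it\Delta}\varphi|\lesssim w_t,\qquad \int|F(f)|\,w_t\,dx\lesssim\la t\ra^{-2}\|f\|_2^{1+p},
\end{equation}
the first bound being uniform for $\varphi$ in bounded subsets of $\mathcal S(\R^d)$. A weak solution satisfies
\begin{equation}\label{weak}
\frac d{dt}\la u(t),e^{it\Delta}\varphi\ra=i\la F(u(t)),e^{it\Delta}\varphi\ra=O_\varphi(\la t\ra^{-2}).
\end{equation}
Hence $e^{-it\Delta}u(t)$ has a weak limit at any infinite endpoint of its interval. By the dispersive estimate and density, we also have
\begin{equation}\label{locdec}
\lim_{t\to\infty}\|e^{it\Delta}f\|_{L^2(|x|\le L\sqrt t)}=0\qquad(f\in L^2,\ L>0).
\end{equation}

For each $u_0\in L^2$ there is a unique maximal strong solution. It conserves mass, and its local existence time is uniform on compact subsets of $L^2$. This is the local theory of Aloui and Tayachi \cite{AT} (see also \cite[Section 2.3]{LMZ}), which uses only that $K$ is real and belongs to $L^{d/b,\infty}$.

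\subsection{The stationary problem}
\begin{lem}\label{L:H}
Let $f\in L^2$ and $W=K|f|^p$. The quadratic form $\int|\nabla\phi|^2-W|\phi|^2$ on $H^1$ defines a self-adjoint operator $H$, and $\mathbf 1_{(-\infty,0]}(H)$ has finite rank. If $\phi\in L^2$ and $\Delta\phi+W\phi\in L^2$, then $\phi\in D(H)\subset H^1$.
\end{lem}
\begin{proof}
We use the H\"older and convolution inequalities in Lorentz spaces \cite{ONeil}. They give $W\in L^{d/2,2/p}$. Since $2/p<\infty$, we can write $W=W_1+W_2$, where $\|W_1\|_{L^{d/2,\infty}}$ is as small as we like and $W_2$ is bounded with compact support. We may therefore assume that $\int|W_1||\phi|^2\le\frac12\|\nabla\phi\|_2^2$, so the form is closed and bounded below. On the range of $\mathbf 1_{(-\infty,0]}(H)$ we have $\|\nabla\phi\|_2^2\le2\int|W_2||\phi|^2$. This range is finite-dimensional, because $\dot H^1\subset L^2_{\rm loc}$ is compact.

Multiplication by $W_1$ maps $L^2$ to $L^{\frac{2d}{d+4},2}$, where $\frac{2d}{d+4}>1$, and it maps $H^1$ to $H^{-1}$. Thus $\mathcal A=(1-\Delta)^{-1}W_1$ has small norm on both $L^2$ and $H^1$. If $\phi$ is as in the last assertion, then $(1-\mathcal A)\phi\in H^2$. The Neumann series gives $\phi\in H^1$, and so $\phi\in D(H)$.
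\end{proof}

\begin{lem}\label{L:Q}
If $0\ne Q\in L^2$ and $\Delta Q+F(Q)=\omega Q$ with $\omega\in\R$, then $Q\in H^1$ and $\omega>0$. Moreover, $\inf_{\mathcal Q}M>0$, and for each $M_0$ the set $\{Q\in\mathcal Q:M(Q)\le M_0\}$ is compact in $H^1$.
\end{lem}
\begin{proof}
Lemma \ref{L:H} gives $Q\in H^1$, and elliptic regularity gives $Q\in H^2_{\rm loc}(\R^d\setminus\{0\})$. Test the equation with $Q$ and with $x\cdot\nabla Q$, the latter cut off near $0$ and near infinity. Only the radial derivative of $K$ occurs. With $P=\int K|Q|^{p+2}$, we find
\[
\|\nabla Q\|_2^2+\omega\|Q\|_2^2=P,\qquad \tfrac{d-2}2\|\nabla Q\|_2^2+\tfrac d2\omega\|Q\|_2^2=\tfrac{d-b}{p+2}P.
\]
Therefore $\|\nabla Q\|_2^2=\frac2{p+2}P$ and $\omega\|Q\|_2^2=\frac p2\|\nabla Q\|_2^2$, so $\omega>0$. The bound $P\lesssim\|Q\|_2^p\|\nabla Q\|_2^2$ shows that the mass is bounded below. The second identity shows that solitons of bounded mass are bounded in $H^1$. Finally, $Q=(1-\Delta)^{-1}F(Q)$ on $\mathcal Q$, and $F:H^1\to H^{-1}$ is compact, since $p<\frac{4-2b}{d-2}$ and $K$ decays at infinity.
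\end{proof}

\section{Reduction to non-radiative solutions}\label{S:3}
In this section $k$ is any bounded real function.

\subsection{A double Duhamel estimate}
Put $\kappa=\min\{b,\frac{1-p}2\}$ and $\eps=\frac{b\kappa}{2(d+2b)}$, and let $\varpi(R)=\min\{R,R^{-1}\}^\eps$.

\begin{lem}\label{L:DD}
Let $u$ be a weak solution on $[s_0,\infty)$, $s_0\le0$, extended by zero for $s<s_0$. Set
\[
I_\pm=\int_{\pm s>0}e^{-is\Delta}P_1F(u(s))\,ds,\qquad
\mathcal E=\sum_R\varpi(R)\int_\R\la s\ra^{-1-\eps}\mu_R(u(s))^{2+2p}\,ds.
\]
There is $\delta=\delta(d,b)>0$ such that, for $|\zeta|\le\frac14$,
\[
|\la I_+,I_-\ra|\lesssim\mathcal E,\qquad |\la(e^{i\zeta\cdot x}-1)I_+,I_-\ra|\lesssim|\zeta|^\delta\mathcal E .
\]
\end{lem}
\begin{proof}
For dyadic $R,T\ge1$, let $G_{R,T}$ be the restriction of $F(u)$ to $x\in A_R$, $T\le|s|<2T$. When $R=1$ or $T=1$, we use $|x|<2$ or $|s|<2$ instead. Let $I_\pm^{R,T}$ be the contribution of $G_{R,T}$ to $I_\pm$. For fixed $T$ the sum over $R$ converges in $L^2$, by \eqref{Fq}. The sum over $T$ then converges weakly in $L^2$, by \eqref{weak}. It therefore suffices to estimate, summably, the numbers
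\[
\mathcal B=\la e^{i\zeta\cdot x}I_+^{R,T},I_-^{R',T'}\ra .
\]
Let $\Theta=\max\{T,T'\}$ and $S=\max\{R,R',\Theta\}$. We claim that
\begin{equation}\label{B}
|\mathcal B|\lesssim S^{-2\eps}\mathcal E.
\end{equation}
The two factors play symmetric roles, so assume $R\le R'$.

Put $g_R=\mu_R(u)^{1+p}$ for $R\ge2$, and $g_1=\sum_{R\le1}R^{d/2-2}\mu_R(u)^{1+p}$. By \eqref{Fq} and Bernstein's inequality,
\[
\|G_{R,T}(s)\|_1\lesssim R^{d/2}g_R(s),\qquad \|P_{\le4}G_{R,T}(s)\|_q\lesssim R^{-b}g_R(s).
\]
The definition of $\mathcal E$ gives
\[
\int_{|s|<2\Theta}g_R^2\,ds\lesssim\Theta S^{2\eps}\mathcal E,\qquad \int_{|s|<2\Theta}g_R\,ds\lesssim\Theta S^{\eps}\mathcal E^{1/2},
\]
and the same bounds hold for $R'$. We have
\[
\mathcal B=\iint_{s>0>s'}\la \mathcal L_{s,s'}G_{R,T}(s),G_{R',T'}(s')\ra\,ds\,ds',\qquad
\mathcal L_{s,s'}=P_1e^{is'\Delta}e^{i\zeta\cdot x}e^{-is\Delta}P_1 .
\]
The kernel of $\mathcal L_{s,s'}$ is
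\[
(2\pi)^{-d}\int e^{ix\cdot(\xi+\zeta)-iy\cdot\xi+is|\xi|^2-is'|\xi+\zeta|^2}\psi(\xi)\psi(\xi+\zeta)\,d\xi .
\]
Let $\sigma=|s|+|s'|$, so that $\la\sigma\ra\approx\Theta$. The kernel is $O(\Theta^{-d/2})$. The gradient of its phase is $x-y+2\sigma\xi-2s'\zeta$, and $|2\sigma\xi-2s'\zeta|\ge\sigma/2$. So the kernel is $O_n(\Theta^{-n})$ for every $n$ when $|x-y|\le\sigma/4$. This proves \eqref{B} if $R'\le S/16$.

Suppose now that $R'>S/16$. By interpolation, $\|\mathcal L_{s,s'}\|_{L^q\to L^{q'}}\lesssim\Theta^{b-2}$. Since $\mathcal L_{s,s'}=P_{\le4}\mathcal L_{s,s'}P_{\le4}$, we obtain
\begin{equation}\label{B1}
|\mathcal B|\lesssim\Theta^{b-2}(RR')^{-b}\Theta^2S^{2\eps}\mathcal E\lesssim R^{-b}S^{2\eps}\mathcal E .
\end{equation}
For a second bound, let $h(s')=\int_{s>0}\mathcal L_{s,s'}G_{R,T}(s)\,ds$. The kernel bound gives
\[
\|h(s')\|_\infty\lesssim R^{d/2}\Theta^{1-d/2}S^\eps\mathcal E^{1/2}.
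\]
Expanding the square and using the dispersive estimate, we also get
\[
\|h(s')\|_2^2\lesssim\|I_+^{R,T}\|_2^2\lesssim R^d\iint_{[0,2\Theta]^2}\frac{g_R(s_1)g_R(s_2)}{\la s_1-s_2\ra^{d/2}}\,ds_1ds_2\lesssim R^d\Theta S^{2\eps}\mathcal E .
\]
Now $\|h\|_{q'}\le\|h\|_2^{1-p}\|h\|_\infty^p$. Pairing $h$ with $G_{R',T'}$ and recalling that $\frac{dp}2=2-b$, we find
\begin{equation}\label{B2}
|\mathcal B|\lesssim R^{d/2}S^{2\eps-b}\Theta^{\,b-\frac{1-p}2}\mathcal E\lesssim R^{d/2}S^{2\eps-\kappa}\mathcal E .
\end{equation}
Since $\min\{R^{-b},R^{d/2}S^{-\kappa}\}\le S^{-4\eps}$, the bounds \eqref{B1} and \eqref{B2} prove \eqref{B}.

There are $O((1+\log S)^3)$ quadruples with a given $S$, so the first assertion follows. For the second, Plancherel's theorem gives $\||x|I_+^{R,T}\|_2\|I_-^{R',T'}\|_2\lesssim S^C\mathcal E$ with $C=C(d)$. Each term of $\la(e^{i\zeta\cdot x}-1)I_+,I_-\ra$ is therefore $O(\min\{|\zeta|S^C,S^{-2\eps}\}\mathcal E)$. Summing completes the proof.
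\end{proof}

\subsection{The radiation and the profiles}
Until the last step of this section, $u\in C([0,\infty);L^2)$ is a weak solution with constant mass, extended by zero for $t<0$. Let $u_+$ be the weak limit of $e^{-it\Delta}u(t)$ as $t\to\infty$, and put
\[
v(t)=u(t)-e^{it\Delta}u_+,\qquad \phi=v(0).
\]
Then
\begin{equation}\label{massv}
\|v(t)\|_2^2\to M(u)-M(u_+),
\end{equation}
and, for $t\ge0$,
\begin{equation}\label{duh}
v(t)=-i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds=e^{it\Delta}\phi+i\int_0^te^{i(t-s)\Delta}F(u(s))\,ds .
\end{equation}

\begin{prop}\label{P:loc}
There are $e_N(t)\ge0$ such that $e(t):=\sum_Ne_N(t)\to0$ as $t\to\infty$, and
\begin{align}
\|P_Nv(t)\|_2^2&\lesssim e_N(t)+\sum_R\varpi(NR)\int_\R\la s\ra^{-1-\eps}\mu_R\big(u(t+N^{-2}s)\big)^{2+2p}ds,\label{K1}\\
\|P_{>N}v(t)\|_{L^2(|x|\ge R)}^2&\lesssim(NR)^{-\delta}+e(t)\qquad(NR\ge4),\label{K2}\\
\|P_{\le N}v(t)\|_2&\lesssim\|P_{\le N}\phi\|_2+tN^2.\label{K3}
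\end{align}
\end{prop}
\begin{proof}
Define
\[
e_N(t)=\sup_{|\zeta|\le N/4}|\la e^{i\zeta\cdot x}P_Nv(t),P_Ne^{it\Delta}\phi\ra| .
\]
Since $e_N(t)\le\|P_Nv(t)\|_2\|P_N\phi\|_2$, the tails of $\sum_Ne_N(t)$ are small uniformly in $t$. To show that $e(t)\to0$ we may thus fix $N$, and replace $\phi$ in the definition of $e_N$ by a Schwartz function. We insert the first formula of \eqref{duh}. The source $F(u(s))$, $s\ge t$, is then paired with
\[
e^{i(s-t)\Delta}P_Ne^{-i\zeta\cdot x}P_Ne^{it\Delta}\phi .
\]
Up to a phase, this is the translate by $2t\zeta$ of $e^{is\Delta}\varphi_\zeta$, where $\varphi_\zeta$ is bounded in $\mathcal S$. So it is $O(w_s)$, and \eqref{tail} gives the bound $O(1/t)$ for the integral.

Apply Lemma \ref{L:DD} to $N^{-d/2}u(t+N^{-2}s,x/N)$. By \eqref{duh}, $-iI_+$ is the rescaling of $P_Nv(t)$, and $iI_-$ is the rescaling of $P_N(v(t)-e^{it\Delta}\phi)$. This gives \eqref{K1}. It also gives, for $|\zeta|\le N/4$,
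\[
\|(e^{i\zeta\cdot x}-1)P_Nv(t)\|_2^2=-2\operatorname{Re}\la(e^{i\zeta\cdot x}-1)P_Nv(t),P_Nv(t)\ra\lesssim(|\zeta|/N)^\delta+e_N(t).
\]
The functions on the left have frequencies comparable to $N$, so they are almost orthogonal. Hence
\[
\|(e^{i\zeta\cdot x}-1)P_{>N}v(t)\|_2^2\lesssim(|\zeta|/N)^\delta+e(t).
\]
Averaging over $|\zeta|\le1/R$ gives \eqref{K2}. Finally, \eqref{K3} follows from \eqref{Flow} and the second formula of \eqref{duh}.
\end{proof}

Taking $N\approx(Lt)^{-1/2}$ and $R=L\sqrt t$ in \eqref{K2} and \eqref{K3}, we obtain
\begin{equation}\label{parab}
\limsup_{t\to\infty}\|v(t)\|_{L^2(|x|\ge L\sqrt t)}^2\lesssim L^{-\delta/2}+L^{-2}.
\end{equation}

\begin{prop}[Profiles]\label{P:prof}
Let $t_n\to\infty$ and $\lambda_n>0$. Put $u_n(s,x)=\lambda_n^{d/2}u(t_n+\lambda_n^2s,\lambda_nx)$, and define $v_n$ from $v$ in the same way. Along a subsequence, $s_n=-t_n/\lambda_n^2\to s_*\in[-\infty,0]$, and there is a non-radiative solution $U$ such that:
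\begin{enumerate}
\item[(a)] $U(s)=0$ for $s\le s_*$;
\item[(b)] $v_n(0)\to U(0)$ weakly in $L^2$ and strongly in $L^2_{\rm loc}(\R^d\setminus\{0\})$;
\item[(c)] $u_n(s)\to U(s)$ in $L^2_{\rm loc}(\R^d\setminus\{0\})$, locally uniformly for $s>s_*$.
\end{enumerate}
\end{prop}
\begin{proof}
For $s\ge s_n$ we have $(i\partial_s+\Delta)v_n=-F(u_n)$. By \eqref{Fq}, the $v_n$ are weakly equicontinuous there. Along a subsequence, $v_n(s)\rightharpoonup U(s)$ locally uniformly for $s>s_*$.

If $s_*>-\infty$, then $\lambda_n\to\infty$, so $v_n(s_n)=\lambda_n^{d/2}\phi(\lambda_n\cdot)\rightharpoonup0$. Thus $U(s)\rightharpoonup0$ as $s\downarrow s_*$, and we extend $U$ by zero. In every case $U$ is weakly continuous on $\R$ and $v_n(0)\rightharpoonup U(0)$. By \eqref{K2} and local compactness of the embedding $H^1\subset L^2$, this convergence is strong on compact subsets of $\R^d\setminus\{0\}$. This proves (a) and (b).

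For $s$ in a compact subset of $(s_*,\infty)$, the time $t=t_n+\lambda_n^2s$ tends to infinity and satisfies $\lambda_n^2\lesssim t$. So \eqref{K2} again makes the convergence of $v_n(s)$ locally strong, and \eqref{locdec} shows that $u_n(s)-v_n(s)\to0$ in $L^2_{\rm loc}$. This proves (c). By \eqref{Fq}, $F(u_n(s))\to F(U(s))$ in $L^1_{\rm loc}(\R^d)$. Thus $U$ is a weak solution on $(s_*,\infty)$, and therefore on $\R$.

Let $\varphi\in\mathcal S$. By \eqref{duh} and \eqref{tail}, $|\la v_n(s),e^{is\Delta}\varphi\ra|\lesssim_\varphi1/s$ for $s\ge1$, and this bound passes to $U$. If $s_*>-\infty$, we are done. If $s_*=-\infty$, then $\phi_n=\lambda_n^{d/2}(e^{it_n\Delta}\phi)(\lambda_n\cdot)\rightharpoonup0$ by \eqref{locdec}. The second formula of \eqref{duh} gives
\[
|\la v_n(s),e^{is\Delta}\varphi\ra-\la\phi_n,\varphi\ra|\lesssim_\varphi1/|s|\qquad(s_n\le s\le-1).
\]
Hence $U$ is non-radiative.
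\end{proof}

\subsection{The decomposition into solitons}
\begin{proof}[\textbf{Proof of Theorem \ref{T:red}}]
Suppose first that $T_+=\infty$. Part (a) is \eqref{massv} together with \eqref{parab}. For part (b), assume the Liouville property. In Proposition \ref{P:prof}, either $U=0$, or $U$ is a standing wave and $\lambda_n/\sqrt{t_n}\to0$. Let $\mathcal Q_*=\{Q\in\mathcal Q:M(Q)\le M(u)\}$, which is compact by Lemma \ref{L:Q}.

\medskip\noindent\textbf{Step 1: extraction of the solitons.}
Let $t_n\to\infty$. Suppose we have found $l\ge0$ solitons $Q_j$ and scales $\lambda_n^j=o(\sqrt{t_n})$, with mutual ratios tending to $0$ or $\infty$, such that $v(t_n)_{[1/\lambda_n^j]}\rightharpoonup Q_j$. Put
\[
r_n=v(t_n)-\sum_{j\le l}(Q_j)_{[\lambda_n^j]}.
\]
If $\|r_n\|_B\not\to0$, pass to a subsequence and choose $R_n$ with $\mu_{R_n}(r_n)\ge c>0$. By Proposition \ref{P:prof}(b), a subsequence of $(r_n)_{[1/R_n]}$ converges in $L^2_{\rm loc}(\R^d\setminus\{0\})$, and its limit is not zero. It follows that each ratio $R_n/\lambda_n^j$ tends to $0$ or $\infty$ along a further subsequence. The limit is therefore also the weak limit of $v(t_n)_{[1/R_n]}$, so it is a rescaled soliton. This provides $Q_{l+1}$ and $\lambda_n^{l+1}$.

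By orthogonality and \eqref{massv}, $\sum_jM(Q_j)\le M(u)$. So the process stops after at most $J_0=M(u)/\inf_{\mathcal Q}M$ steps, and then $\|r_n\|_B\to0$.

\medskip\noindent\textbf{Step 2: the number of solitons.}
For integers $0\le J\le J_0$, let
\[
\mathbf d_J(t)=\inf\Big\{\Big\|v(t)-\sum_{j=1}^J(Q_j)_{[\lambda_j]}\Big\|_B+\sum_{j=1}^J\frac{\lambda_j}{\lambda_{j+1}}:\ Q_j\in\mathcal Q_*,\ \lambda_j>0,\ \lambda_{J+1}=\sqrt t\Big\}.
\]
By Step 1, $\min_J\mathbf d_J(t)\to0$.

We use the following uniqueness property. Suppose that the difference of two sequences of such sums tends to zero in $B$, and that the scale ratios in each sum tend to zero. By compactness, we may assume that all the solitons converge. Each scale of one sum carries a nonzero weak limit, so along a subsequence it is comparable to a scale of the other. Hence the two sums have the same number of terms, and the masses of the corresponding terms have the same limits.

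It follows that, for some $c>0$ and $t_0$, the relatively open sets $\{t\ge t_0:\mathbf d_J(t)<c\}$ are disjoint and cover $[t_0,\infty)$. By connectedness, $\mathbf d_J(t)\to0$ for a single $J$. Choosing almost minimizers gives \eqref{dec} with (i) and (ii).

Two consequences will be needed. By (i), (ii) and compactness of $\mathcal Q_*$,
\begin{equation}\label{pyth}
\|v(t)\|_2^2=\sum_{j=1}^JM(Q_j(t))+\|r(t)\|_2^2+o(1).
\end{equation}
Also,
\begin{equation}\label{besov}
\sup_N\|P_Nr(t)\|_2\to0.
\end{equation}
Indeed, $\|P_Nr\|_{L^2(|x|\le L/N)}\lesssim_L\|r\|_B$. On $|x|>L/N$, we control $P_Nv=(P_{>N/2}-P_{>N})v$ by \eqref{K2}. The contribution of each soliton to this region tends to zero as $L\to\infty$, uniformly in $N$, in the scale, and in $\mathcal Q_*$.

\medskip\noindent\textbf{Step 3: convergence in $L^2$.}
Call $N$ an \emph{$L$-gap frequency at time $t$} if $N\sqrt t\ge L$ and $N\lambda_j(t)\notin[L^{-1},L]$ for $1\le j\le J$. Fix $\theta>0$ and $A>1$. If $L$ and $t$ are large enough, every $L$-gap frequency satisfies
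\begin{equation}\label{gap}
\mu_R\big(u(t+N^{-2}s)\big)\le\theta\qquad\text{for }|s|\le A,\quad A^{-1}\le NR\le A .
\end{equation}
If not, take counterexamples $(t_n,N_n)$ with $L_n,t_n\to\infty$, and apply Proposition \ref{P:prof} with $\lambda_n=1/N_n$. Then $s_*=-\infty$, and $U(0)=0$ by (ii). The Liouville property gives $U=0$, which contradicts part (c) of that proposition.

Insert \eqref{gap} in \eqref{K1}. Outside the range of \eqref{gap}, a part of the weights supplies a factor $A^{-\eps/2}$. For $t\in[T,2T]$ and $T$ large, we obtain
\begin{multline*}
\sum_{N\ {\rm gap}}\|P_Nv(t)\|_2^2\lesssim e(t)\\
+(\theta^{2p}+A^{-\eps/2})\sum_{N^2T\ge1}\sum_R\varpi(NR)^{1/2}\int_\R\frac{N^2\mu_R(u(t'))^2}{\la N^2(t'-t)\ra^{1+\eps/2}}\,dt'.
\end{multline*}
Uniformly for $N^2T\ge1$,
\[
\frac1T\int_T^{2T}\frac{N^2\,dt}{\la N^2(t'-t)\ra^{1+\eps/2}}\lesssim\frac1T\Big\la\frac{t'}T\Big\ra^{-1-\eps/2}.
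\]
So we may average in $t$, sum in $N$, and then sum in $R$ using conservation of mass. This gives
\[
\limsup_{T\to\infty}\frac1T\int_T^{2T}\sum_{N\ {\rm gap}}\|P_Nv(t)\|_2^2\,dt\lesssim\theta^{2p}+A^{-\eps/2}.
\]
By \eqref{K3}, the frequencies with $N\sqrt t\le L^{-1}$ contribute $O(L^{-4})+o(1)$ to $\|v(t)\|_2^2$. At these frequencies and at the gap frequencies, the total mass of the solitons is small when $L$ and $t$ are large, by compactness of $\mathcal Q_*$. There remain $O((J+1)\log L)$ frequencies, and \eqref{besov} applies to them. Letting $T\to\infty$, then $L\to\infty$, and finally $\theta\to0$ and $A\to\infty$, we conclude that
\begin{equation}\label{mean}
\frac1T\int_T^{2T}\|r(t)\|_2^2\,dt\to0 .
\end{equation}
This implies (iii).

\medskip\noindent\textbf{Step 4: the masses.}
Choose $t_n\to\infty$ such that $\|r(t_n)\|_2\to0$ and $Q_j(t_n)\to Q_j^*$. Then \eqref{massv} and \eqref{pyth} give (iv). In particular, $J=0$ if and only if $\|v(t)\|_2\to0$.

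By the uniqueness property in Step 2, $M(Q_j(t_n))-M(Q_j(t_n'))\to0$ whenever $t_n,t_n'\to\infty$ and $\|v(t_n)-v(t_n')\|_2\to0$. Since $v$ is continuous, the limit points of $M(Q_j(t))$ form an interval, contained in $M(\mathcal Q_*)$. If the set of soliton masses has empty interior, each $M(Q_j(t))$ thus converges. Then $\|r(t)\|_2$ converges by \eqref{pyth}, and its limit is zero by \eqref{mean}.

\medskip\noindent\textbf{Step 5: finite time blowup.}
Let $T_+<\infty$, and define $\widetilde u$ by \eqref{pc} with $T=T_+$. This is a continuous weak solution with constant mass on a half-line, so the results above apply to it.

Put $\tau=T_+-t$. The map \eqref{pc} is an $L^2$ isometry at each time. It preserves the norm $B$ and takes free waves to free waves. It takes a scale $\widetilde\lambda$ at time $1/\tau$ to the scale $\lambda=\tau\widetilde\lambda$, and in particular it takes $\tau^{-1/2}$ to $\ell(t)$. This proves part (a).

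In part (b) we have $\lambda_j^2=o(\tau)$. Hence the factor $e^{-i|x|^2/(4\tau)}$ can be removed from the solitons with an error $o(1)$ in $L^2$. The change of time variable turns \eqref{mean} into the same statement on dyadic intervals of $\tau$, which gives (iii). Finally, if $J=0$, then $u(t)$ converges in $L^2$ as $t\to T_+$, and the local theory extends $u$ past $T_+$. So $J\ge1$.
\end{proof}

\section{A Rellich theorem for sources in a cone}\label{S:4}
From now on $k$ is porous and $U$ is a non-radiative solution. After a rotation,
\[
\supp K\subset\mathcal C=\{x:x_1\ge c_0|x|\}\qquad\text{for some }c_0>0.
\]
Write $x=(x_1,x')$ and $G=F(U)$. The goal of this section is the following result.

\begin{prop}\label{P:one}
The solution $U$ is one-sided.
\end{prop}

Let $(\tau,\xi')$ be the Fourier variables of $(t,x')$, and put
\[
\Sigma^\pm=\{(\tau,\xi'):\tau<0,\ \pm(\tau+|\xi'|^2)>0\}.
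\]
Waves with frequencies in $\Sigma^-$ propagate in $x_1$, and those in $\Sigma^+$ are evanescent. By \eqref{weak}, the source $G$ is orthogonal in spacetime to all free waves with Schwartz data. We extend this to evanescent waves by a complex rotation.

\begin{lem}\label{L:evan}
Let $a\in C_c^\infty(\Sigma^+)$ and $\nu=\sqrt{\tau+|\xi'|^2}$. Then
\[
\iint G(t,x)\Big(\int e^{-it\tau-ix'\cdot\xi'-\nu x_1}a(\tau,\xi')\,d\tau\,d\xi'\Big)dx\,dt=0 .
\]
\end{lem}
\begin{proof}
Fix a unit vector $e\perp e_1$. Let $\mathcal J\xi=(\xi\cdot e)e_1-\xi_1e$ and $\mathcal R_z=e^{z\mathcal J}$ for $z\in\C$. For real $z$, this is a rotation. For $z=\beta-i\alpha$ and real $\xi$,
\[
\operatorname{Im}\mathcal R_z\xi=-(\sinh\alpha)\,\mathcal R_\beta\mathcal J\xi .
\]
Choose $c_1>0$ so small that
\[
x\cdot\mathcal R_\beta\mathcal J\xi\ge\tfrac{c_0}2|x||\xi|\qquad\text{for }x\in\mathcal C,\quad|\beta|<c_1,\quad\big|\xi/|\xi|-e\big|<c_1.
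\]
Let $h\in C_c^\infty(\R^d\setminus\{0\})$ be supported in this cone of frequencies, and set
\[
\Psi_z(t,x)=\int e^{it|\xi|^2-ix\cdot\mathcal R_z\xi}h(\xi)\,d\xi .
\]
For $x\in\mathcal C$, $\xi\in\supp h$, $|\beta|<c_1$ and bounded $\alpha\ge0$, we have
\[
\big|\nabla_\xi^je^{-ix\cdot(\mathcal R_z-\mathcal R_\beta)\xi}\big|\lesssim_j(\alpha|x|)^je^{-c\alpha|x|}\lesssim_j1 .
\]
We may therefore absorb this factor in the amplitude $h$. By \eqref{tail}, $|\Psi_z(t,x)|\lesssim w_t(x)$ on $\mathcal C$, uniformly in such $z$, and $|G|w_t$ is integrable in spacetime.

It follows that $z\mapsto\iint G\Psi_z\,dx\,dt$ is holomorphic for $|\beta|<c_1$, $\alpha>0$, and continuous up to $\alpha=0$. It vanishes for $\alpha=0$, since $\overline{\Psi_\beta}$ is a free wave. Hence it vanishes identically.

Now take $z=-i\alpha$ with $\alpha>0$, and $h(\varrho\vartheta)=\varrho^{1-d}h_1(\varrho)h_2(\vartheta)$ in polar coordinates. Integration by parts shows that the $\varrho$-integral in $\Psi_z$ is $O(\la t\ra^{-2}e^{-c|x|})$ on $\mathcal C$, uniformly in $\vartheta$. So we may let $h_2$ tend to the Dirac mass at $e$. Since $\mathcal R_{-i\alpha}e=e\cosh\alpha-ie_1\sinh\alpha$, we get
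\[
\iint G(t,x)\Big(\int_0^\infty e^{it\varrho^2-i\varrho(\cosh\alpha)e\cdot x-\varrho(\sinh\alpha)x_1}h_1(\varrho)\,d\varrho\Big)dx\,dt=0
\]
for all $h_1\in C_c^\infty(0,\infty)$. The map $(\varrho,\alpha,e)\mapsto(-\varrho^2,\varrho(\cosh\alpha)e)$ is a diffeomorphism from $(0,\infty)^2\times\Sp^{d-2}$ onto $\Sigma^+$, and $\nu=\varrho\sinh\alpha$. Integrating in $\alpha$ and $e$ proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:one}}]
Let $\eta\in\mathcal T$ and $V=\eta*U$. We must show that $V=0$.

\medskip\noindent\textbf{Step 1: the half-space $x_1<0$.}
Let $\varphi\in C_c^\infty(-L,0)$, and let $a$ belong to $C_c^\infty(\Sigma^+)$ or $C_c^\infty(\Sigma^-)$. We claim that
\begin{equation}\label{test}
\iint U\chi\,dx\,dt=0,\qquad \chi=\varphi(x_1)\int e^{-it\tau-ix'\cdot\xi'}a\,d\tau\,d\xi' .
\end{equation}
Let $y(x_1;\tau,\xi')$ be a solution of $\partial_1^2y-(\tau+|\xi'|^2)y=\varphi$, chosen below, and put
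\[
\Psi=\int e^{-it\tau-ix'\cdot\xi'}a\,y\,d\tau\,d\xi'.
\]
Then $(-i\partial_t+\Delta)\Psi=\chi$, and the equation for $U$ gives
\begin{equation}\label{green}
\int_{-T}^T\!\int U\chi\,dx\,dt=-\int_{-T}^T\!\int G\Psi\,dx\,dt-i\Big[\int U\Psi\,dx\Big]_{-T}^T .
\end{equation}

On $\Sigma^+$, take $y=-\frac1{2\nu}e^{-\nu|\cdot|}*\varphi$, with convolution in $x_1$. Then $\Psi$ is a Schwartz function of $(t,x)$. For $x_1\ge0$ it has the form treated in Lemma \ref{L:evan}. So \eqref{test} follows from \eqref{green}.

On $\Sigma^-$, take the solution $y$ that vanishes for $x_1\ge0$. Then $G\Psi=0$. For $x_1\le-L$, the function $y$ is a combination of $\exp(\pm ix_1\sqrt{-\tau-|\xi'|^2})$ with smooth coefficients. Changing variables from $\tau$ to $\xi_1$, we see that
\[
\overline{\Psi(t)}=e^{it\Delta}(\varphi_++\varphi_-)\quad\text{for }x_1\le-L,\qquad \widehat{\varphi_\pm}\in C_c^\infty(\{\pm\xi_1>0\}).
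\]
In the slab $-L\le x_1\le0$, the function $\Psi$ decays rapidly in $(t,x')$. By nonstationary phase,
\[
\big\|\overline{\Psi(t)}-e^{it\Delta}\varphi_\mp\big\|_2\to0\qquad\text{as }t\to\pm\infty.
\]
As $U$ is non-radiative, the boundary terms in \eqref{green} tend to zero. This proves \eqref{test}.

Consequently, the Fourier transform of $\int V\varphi\,dx_1\in L^\infty_tL^2_{x'}$ is supported in $\{\tau+|\xi'|^2=0\}$. It is a distribution of order at most $2$, so it is annihilated by $(\tau+|\xi'|^2)^3$. For $x_1<0$ the function $V$ solves the free equation, and multiplication by $\tau+|\xi'|^2$ acts on it as $\partial_1^2$. Therefore $\partial_1^6V=0$ for $x_1<0$. Since $V(t)\in L^2$, we conclude that $V=0$ there.

\medskip\noindent\textbf{Step 2: the complement of $\supp K$.}
A compact totally disconnected set has topological dimension zero, so it cannot disconnect a sphere of dimension at least two \cite[Chapter IV]{HW}. Hence $\Omega=\R^d\setminus\supp K$ is connected.

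In $\Omega$ we have $\Delta^jV=(-i\partial_t)^jV$. As $\hat\eta$ has compact support, $\|\Delta^jV(t)\|_{L^2(\Omega)}\le C^{j+1}$. The series $\sum_j\frac{s^{2j}}{(2j)!}(-\Delta)^jV(t,x)$ therefore defines a harmonic function of $(x,s)\in\Omega\times\R$. So $V(t)$ is real analytic in $\Omega$, and by Step 1 it vanishes there.

\medskip\noindent\textbf{Step 3: the support of $K$.}
By \eqref{Fq} and elliptic regularity, $V(t)\in W^{2,q}_{\rm loc}(\R^d\setminus\{0\})$. Thus a representative of $V(t)$ is continuous on almost every line in $\{x_1>0\}$ parallel to $e_2$. Radial projection embeds such a line in the sphere, so the line meets $\supp K$ in a totally disconnected set. Hence $\Omega$ is open and dense in the line, and Step 2 gives $V(t)=0$ almost everywhere.
\end{proof}

\section{Rigidity}\label{S:5}
We first show that one-sided solutions are as regular as solutions of a parabolic equation.

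\begin{lem}\label{L:reg}
Let $\overline D\subset\R^d\setminus\{0\}$ be a closed ball. The functions $U$, $\nabla U$ and $\partial_tU$ are bounded and continuous on $\R\times D$. Moreover, $U(t)$ is bounded in $W^{2,s}(D)$, uniformly in $t$, for every $s<\infty$.
\end{lem}
\begin{proof}
Take $\chi_0\in C^\infty(\R)$ equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[-\frac14,\infty)$. Let $\Gamma(t,x)$ be the kernel of the spacetime multiplier
\[
\frac{\chi_0(\tau/\la\xi\ra^2)}{\tau+\la\xi\ra^2}.
\]
The derivative $\partial_\tau^j\nabla_\xi^l$ of this symbol is $O\big((|\tau|^{1/2}+\la\xi\ra)^{-2-2j-l}\big)$. So $\Gamma$ is smooth away from $(0,0)$, decays rapidly at infinity with its derivatives, and satisfies
\begin{equation}\label{Gamma}
|\partial_t^j\nabla_x^l\Gamma(t,x)|\lesssim(|t|^{1/2}+|x|)^{-d-2j-l}.
\end{equation}
Let $\chi\in C_c^\infty(\R^d\setminus\{0\})$ equal $1$ near $\overline D$. By Proposition \ref{P:one}, $\chi U$ has its time spectrum in $\tau\ge0$. Writing $\star$ for spacetime convolution, we thus have
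\[
\chi U=\Gamma\star h-\Gamma\star([\Delta,\chi]U),\qquad h=\chi(F(U)+U).
\]
The second term is smooth on $\R\times D$, with bounded derivatives.

By \eqref{Gamma} and Young's inequality, convolution with $\Gamma$ maps $L^\infty_tL^{s_1}_x$ to $L^\infty_tL^{s_2}_x$ when $0\le\frac1{s_1}-\frac1{s_2}<\frac2d$. Suppose $U\in L^\infty_tL^s_{\rm loc}(\R^d\setminus\{0\})$ with $s\ge2$. Then $h\in L^\infty_tL^{s/(1+p)}_x$. Since $\frac2d-\frac ps\ge\frac bd$, we can decrease $\frac1s$ by $\min\{\frac1s,\frac b{2d}\}$. After finitely many steps, $U$ is bounded on $\R\times D$ for every such $D$.

Now $h$ is bounded, so \eqref{Gamma} shows that $U$ and $\nabla U$ are bounded and H\"older continuous on every $\R\times D$. Then $h$ is H\"older continuous in $t$, uniformly in $x$. Therefore
\[
\partial_t(\Gamma\star h)(t,x)=\iint\partial_t\Gamma(t',y)\big[h(t-t',x-y)-h(t,x-y)\big]\,dt'\,dy ,
\]
and the integral converges absolutely. It is bounded, and it is the uniform limit of the continuous functions obtained by removing a neighborhood of $(t',y)=(0,0)$. This proves the assertion on $\partial_tU$. The last assertion follows from $\Delta U=-i\partial_tU-F(U)$ and interior elliptic estimates.
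\end{proof}

The next lemma is a form of the nondegeneracy estimate for the obstacle problem \cite{Caffarelli}.

\begin{lem}\label{L:obst}
Let $O\subset\R^d$ be open, and let $Z\subset O$ be relatively closed and nowhere dense. Let $\Phi\in W^{2,s}_{\rm loc}(O)$, $s>d$, and $\Psi\in C(O)$ satisfy
\[
\Phi=0\ \text{ on }Z,\qquad \Delta\Phi=\Psi\ \text{ on }O\setminus Z .
\]
Then $\Delta\Phi=0$ and $\Psi=0$ almost everywhere on $Z$.
\end{lem}
\begin{proof}
We may assume that $\Phi$ and $\Psi$ are real. The gradient of a Sobolev function vanishes almost everywhere on its zero set, and $W^{1,s}$ functions are differentiable almost everywhere when $s>d$ \cite{EG}. Hence $\nabla\Phi=0$ and $\nabla^2\Phi=0$ almost everywhere on $Z$, and almost every $x_0\in Z$ satisfies
\begin{equation}\label{flat}
\Phi(x)=o(|x-x_0|^2).
\end{equation}
Suppose that $\Psi(x_0)\ne0$ at such a point. Changing signs if necessary, we have $\Psi\ge2dc>0$ in a ball around $x_0$. In this ball $\Delta\Phi=\Psi\mathbf 1_{O\setminus Z}\ge0$. Since $Z$ is nowhere dense, $\Phi$ is not constant near $x_0$. By the strong maximum principle, there are points $y_n\to x_0$ with $\Phi(y_n)>0$.

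Let $\varrho>0$ be small. The function $\Phi(x)-c|x-y_n|^2$ is subharmonic in $B(y_n,\varrho)\setminus Z$, positive at $y_n$, and negative on $Z$. It is thus positive somewhere on the sphere $|x-y_n|=\varrho$. Letting $n\to\infty$, we get $\max_{|x-x_0|=\varrho}\Phi\ge c\varrho^2$. This contradicts \eqref{flat}.
\end{proof}

Let $Z=\supp K\setminus\{0\}$. This set is relatively closed and nowhere dense in $\R^d\setminus\{0\}$.

\begin{prop}\label{P:mod}
For each $x\in Z$, the modulus $|U(t,x)|$ is independent of $t$.
\end{prop}
\begin{proof}
For integers $n\ge0$, let $f_n(z)=z^2|z|^{np}$. This is a $C^2$ function on $\C\simeq\R^2$. We claim that
\begin{equation}\label{ind}
f_n(U(\cdot,x))\in H^\infty_+\qquad\text{for all }x\in Z,\ n\ge0 .
\end{equation}
For $n=0$ this follows from Proposition \ref{P:one} and Lemma \ref{L:reg}, because $H^\infty_+$ is an algebra.

Assume \eqref{ind} for some $n$. By homogeneity, $Df_n(z)[z]=(2+np)f_n(z)$. Since $K|U|^p$ is real, the chain rule and the equation give
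\[
\Delta f_n(U)=h_n-(2+np)Kf_{n+1}(U),
\]
where
\[
h_n=Df_n(U)[-i\partial_tU]+\sum_{j=1}^dD^2f_n(U)[\partial_jU,\partial_jU].
\]
By Lemma \ref{L:reg}, $h_n$ is continuous away from $x=0$, and locally bounded there uniformly in time. Fix $\eta\in\mathcal T$ and $t\in\R$, and put
\[
\Phi=(\eta*f_n(U))(t),\qquad \Phi'=(\eta*f_{n+1}(U))(t),\qquad \Psi=(\eta*h_n)(t).
\]
On $\R^d\setminus\{0\}$, the functions $\Phi'$ and $\Psi$ are continuous, $\Phi\in W^{2,s}_{\rm loc}$ for all $s<\infty$, and
\[
\Delta\Phi=\Psi-(2+np)K\Phi' .
\]
The induction hypothesis says that $\Phi=0$ on $Z$. Off $Z$ we have $K=0$, so $\Delta\Phi=\Psi$ there. Lemma \ref{L:obst} now gives $K\Phi'=0$ almost everywhere. As $\Phi'$ is continuous and $Z$ is the essential support of $K$ away from the origin, $\Phi'=0$ on $Z$. This proves \eqref{ind}.

Fix $x\in Z$ and write $y(t)=U(t,x)$. By \eqref{ind} and the Weierstrass theorem, $y^2\beta(|y|^p)\in H^\infty_+$ for every continuous function $\beta$. If $|y|$ were not constant, we could choose $\beta$ so that this function vanishes on an interval but not identically. That is impossible in $H^\infty_+$.
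\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:L}}]
Let $U\ne0$ be non-radiative. Then $k$ is not zero, so $Z$ has positive measure. By Proposition \ref{P:mod}, the potential $W=K|U(t)|^p$ is independent of $t$. Let $H=-\Delta-W$ be the operator of Lemma \ref{L:H}.

For $\eta\in\mathcal S(\R)$, the function $V=\eta*U$ belongs to $C^\infty(\R;L^2)$ and satisfies $i\partial_tV+\Delta V+WV=0$. By Lemma \ref{L:H}, $V(t)\in D(H)$, so $V(t)=e^{-itH}V(0)$. Since $V$ is one-sided, the spectral theorem shows that it takes values in the finite-dimensional range of $\mathbf 1_{(-\infty,0]}(H)$. Letting $\eta$ tend to the Dirac mass, we obtain
\[
U(t)=\sum_{j=1}^le^{i\omega_jt}\phi_j,\qquad 0\le\omega_1<\dots<\omega_l,\qquad H\phi_j=-\omega_j\phi_j,\quad\phi_j\ne0 .
\]
Suppose $l\ge2$. The coefficient of $e^{i(\omega_l-\omega_1)t}$ in $|U|^2$ is $\phi_l\overline{\phi_1}$. By Proposition \ref{P:mod}, it vanishes almost everywhere on $Z$. So $\phi_1$ or $\phi_l$ vanishes on a set of positive measure.

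However, an $H^1_{\rm loc}$ solution of $\Delta\phi=\mathcal V\phi$ on a connected open set, with $\mathcal V\in L^{d/2}_{\rm loc}$, is identically zero if it vanishes on a set of positive measure \cite{FG,JK}. This applies on $\R^d\setminus\{0\}$, where $W$ is locally bounded by Lemma \ref{L:reg}. Hence $l=1$, and $U=e^{i\omega_1t}\phi_1$ with $\Delta\phi_1+F(\phi_1)=\omega_1\phi_1$. By Lemma \ref{L:Q}, $U$ is a standing wave.
\end{proof}

Theorems \ref{T:red} and \ref{T:L} together prove Theorem \ref{T:1}. Corollary \ref{C:1} follows from Theorem \ref{T:red}(a) and Theorem \ref{T:1}(iv).

\end{document}
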